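\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\half}{\tfrac12}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Wc}{\mathcal W}
\newcommand{\dd}{\,d}
\newcommand{\e}{\operatorname{e}}
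\newcommand{\diag}{\operatorname{diag}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title[The hybrid twelfth moment]{The twelfth moment of Dirichlet $L$-functions at heights above the fourth root of the modulus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $q$ be squarefree. We prove that $\sum_{\chi\bmod q}\int_{-T}^T|L(\half+it,\chi)|^{12}\dd t\ll_\epsilon(qT)^{2+\epsilon}$ whenever $T\ge q^{1/4}$. In this range, which includes prime moduli, the bound removes a factor $q$ from Meurman's estimate of 1984 and is the exact hybrid analogue of Heath-Brown's theorem. The proof combines a large sieve over characters and heights with an amplifier. Cancellation in sums of products of hypergeometric sums reduces the cost of the amplifier to the square root of its length.
\end{abstract}

\maketitle

\section{Introduction and main results}

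For an integer $q\ge1$ and real $T\ge1$ put
\[
  I(q,T)=\sum_{\chi\ (\mathrm{mod}\ q)}\int_{-T}^T\bigl|L(\half+it,\chi)\bigr|^{12}\dd t .
\]
Heath-Brown \cite{HB} proved that $I(1,T)\ll T^{2+\epsilon}$. For general $q$ both the size of the family and its conductor are about $qT$, so the corresponding estimate is $I(q,T)\ll(qT)^{2+\epsilon}$. We establish it for squarefree moduli up to the fourth power of the height.

\begin{theorem}\label{thm:main}
For every squarefree $q$, every $T\ge1$ and every $\epsilon>0$,
\[
  I(q,T)\ \ll_\epsilon\ (qT)^\epsilon\bigl(q^2T^2+q^{9/4}T\bigr).
\]
In particular $I(q,T)\ll_\epsilon(qT)^{2+\epsilon}$ for $T\ge q^{1/4}$.
\end{theorem}

Nothing is assumed about the size of the prime factors of $q$. For $T<q^{1/4}$ the theorem falls short of the exponent $2$, and in particular we do not obtain $q^{2+\epsilon}$ for a prime modulus at bounded height. Remark~\ref{rem:limit} identifies the obstacle.

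The theorem is deduced from a count of large values. We say that $(\chi_r,t_r)$, $1\le r\le R$, are \emph{well-spaced points of height $T$} if the $\chi_r$ are primitive characters modulo $q$, if $T\le1+|t_r|\le2T$, and if $|t_r-t_{r'}|\ge1$ whenever $r\ne r'$ and $\chi_r=\chi_{r'}$.

\begin{theorem}\label{thm:large}
Let $q>1$ be squarefree, let $T\ge1$ and $V>0$, and suppose that $|L(\half+it_r,\chi_r)|\ge V$ at $R$ well-spaced points of height $T$. Then
\[
  R\ \ll_\epsilon\ (qT)^\epsilon\bigl(q^2T^2+q^{9/4}T\bigr)V^{-12}.
\]
\end{theorem}

\subsection{Background}

Meurman \cite{Meurman} proved $I(q,T)\ll q^3T^2(qT)^\epsilon$ for every $q$. Motohashi \cite{Motohashi} studied the twelfth moment of a single $L$-function of prime modulus, working under the hypothesis $T\ge q^{1/2}$. A second general estimate follows from the fourth moment and the Weyl bound
\[
  L(\half+it,\chi)\ll(q(1+|t|))^{1/6+\epsilon}
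\]
of Petrow and Young \cite{PY}, namely $I(q,T)\ll(qT)^{7/3+\epsilon}$. For prime $q$ we have found no published bound for $I(q,T)$ that improves on these two when $q$ is a positive power of $T$. At $T=q^{1/4}$ they are $q^{7/2+\epsilon}$ and $q^{35/12+\epsilon}$, while Theorem~\ref{thm:main} gives $q^{5/2+\epsilon}$.

More is known when the modulus has divisors of every size. Nunes \cite{Nunes} proved the analogue of Heath-Brown's bound at the central point for smooth squarefree $q$, and Mili\'cevi\'c and White \cite{MW} proved it for powers of a fixed odd prime. The latter paper raises the question of a hybrid moment. The exponent $2$ has recently been lowered slightly for $\zeta(s)$ by de Faveri and Pandey \cite{dFP}, and in the depth aspect by Miao and Zhang \cite{MZ}.

The arguments of \cite{HB,Nunes,MW} shorten the family to a subinterval in $t$ or to a coset of a subgroup of characters of smaller modulus. This has to be done at every scale up to the cube root of the conductor. When $q$ is prime only the variable $t$ can be used, and it is long enough only if $T\ge(qT)^{1/3}$, that is, if $T\ge q^{1/2}$. The main work of this paper is to pass that point.

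\subsection{Consequences}

Interpolation with the fourth moment gives the intermediate moments.

\begin{corollary}\label{cor:moments}
Let $q$ be squarefree, $T\ge q^{1/4}$ and $4\le k\le12$. Then
\[
  \sum_{\chi\ (\mathrm{mod}\ q)}\int_{-T}^T\bigl|L(\half+it,\chi)\bigr|^{k}\dd t\ \ll_\epsilon\ (qT)^{1+\frac{k-4}8+\epsilon}.
\]
\end{corollary}

The case $R=1$ of Theorem~\ref{thm:large} reads
\[
  L(\half+it,\chi)\ll(qT)^\epsilon\bigl((qT)^{1/6}+q^{3/16}T^{1/12}\bigr),\qquad T=1+|t| .
\]
This is not new, in view of \cite{PY}, but it measures the strength of the theorem. It contains Burgess's bound \cite{Burgess} at $T=1$ and the Weyl bound for $T\ge q^{1/4}$. Neither is used in the proof.

\subsection{Outline of the proof}\label{sec:outline}

Until the proof of Theorem~\ref{thm:main}, $q>1$ is squarefree and $X=qT$. We write $\e(x)=e^{2\pi ix}$, and $\omega(q)$ for the number of prime factors of $q$. The letter $\epsilon$ denotes an arbitrarily small positive number, which may change from one occurrence to the next and on which implied constants may depend. We may assume that $X$ is large. Fix well-spaced points of height $T$, and put
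\[
  \Sigma=\sum_{r\le R}\bigl|L(\half+it_r,\chi_r)\bigr|^2 .
\]
Theorem~\ref{thm:large} comes from two inequalities of Hal\'asz--Montgomery type.

\begin{proposition}\label{prop:A}
For $1\le K\le T^{1/2}$,
\[
  \Sigma^2\ll X^\epsilon\bigl(RXK^{-2}+R^2X^{1/2}K\bigr).
\]
\end{proposition}

\begin{proposition}\label{prop:B}
Put $B=q^{1/2}T+q^{5/8}T^{1/2}$. For $1\le P\le q^{1/4}$,
\[
  \Sigma^2\ll X^\epsilon\bigl(RqP^{-1}+R^2BP^{1/2}\bigr).
\]
\end{proposition}

The first has the shape of the estimate behind Jutila's sixth moment for cusp forms \cite[Chapter 4]{Jutila}, which is a large sieve over heights and Farey fractions of order $K$. The diagonal term is divided by $K^2$, and the off-diagonal term is multiplied by the square root of this. That rate of exchange is what produces the power $V^{-12}$. It is available only up to $K^2=T$, where the two terms are $Rq$ and $R^2q^{1/2}T$. When $T\ge q^{1/4}$, Proposition~\ref{prop:B} continues from there at the same rate.

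By the approximate functional equation, $|L|^2$ is bounded by sums of $\chi(n/m)(n/m)^{-it}$ over lattice points $(n,m)$. In Section~\ref{sec:reduction} we sum also over the sublattices of prime index $\ell\asymp P$, and write the result as an integral over closed horocycles. We thicken the horocycles and apply Cauchy's inequality. This leaves a sum of $H(\beta)J(\beta/\sqrt{\det\beta})$ over integer matrices $\beta=\mat abcd$, where $H$ is a complete character sum comparing two characters and $J$ is an integral comparing two heights. With no amplifier, Weil's bound for $H$ and van der Corput's bound for $J$ prove Proposition~\ref{prop:A} (Section~\ref{sec:local}).

With the amplifier, estimating term by term would give $P$ in place of $P^{1/2}$ in Proposition~\ref{prop:B}. However, apart from characters of the separate entries, $H(\beta)$ is a hypergeometric sum $q^{1/2}\Phi(ad/bc)$, and $J$ has a similar form. So the off-diagonal term is essentially
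\[
  \sum_{m,n}\alpha_m\,\alpha'_n\,x_{m-n}\,\Phi(m/n),\qquad |m|,|n|\asymp P^2T^2,\quad m-n\asymp P^2 ,
\]
with three sets of coefficients that we treat as unknown. Two applications of Cauchy's inequality remove $\alpha$ and $\alpha'$. The remaining coefficients are unchanged when all the variables are translated together, and the sum over translations has length $P^2T^2$. We complete it and apply Deligne's theorem (Section~\ref{sec:det}). This saves the required factor $P^{1/2}$ as soon as $T^2\ge q^{1/2}$. Section~\ref{sec:end} finishes the proofs.

Several of the tools have a history. The amplification method is that of Duke, Friedlander and Iwaniec \cite{DFI}. The sums $H(\beta)$ are the correlation sums that arise in Bykovskii's amplified second moment \cite{Byk} and in its extension by Fouvry, Kowalski and Michel \cite{FKM1}, where they are bounded individually. Thickening a period and applying Sobolev's inequality is a device familiar from the work of Bernstein and Reznikov \cite{BR}. Lemma~\ref{lem:four} is an argument of Goursat type, as in \cite{Katz,FKM2}.

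\section{The approximate functional equation}

\begin{lemma}\label{lem:afe}
Let $\delta>0$. There are a number $M$ with $\half\le M\le X^{1/2+\delta}$, and smooth functions $w_r$ supported in $[1,1.01]$ with $w_r^{(j)}\ll_{j,\delta}1$, such that
\[
  \Sigma\ \ll_\delta\ R+\frac{(\log X)^2}M\sum_{r\le R}|A_r|^2,\qquad A_r=\sum_n\chi_r(n)n^{-it_r}w_r\Bigl(\frac nM\Bigr).
\]
\end{lemma}

\begin{proof}
By \cite[Theorem 5.3 and Proposition 5.4]{IK},
\[
  \bigl|L(\half+it_r,\chi_r)\bigr|\le2\Bigl|\sum_{n\ge1}\frac{\chi_r(n)}{n^{1/2+it_r}}\mathcal V_r\Bigl(\frac n{\sqrt X}\Bigr)\Bigr|,
\]
where $y^j\mathcal V_r^{(j)}(y)\ll_{j,A}(1+y)^{-A}$ and $A$ is as large as we please. Insert a smooth partition of unity $1=\sum_M\phi(n/M)$, with $\phi$ supported in $[1,1.01]$ and $M$ running over the integer powers of $1.004$. The terms with $M>X^{1/2+\delta}$ contribute $O(1)$. Apply Cauchy's inequality to the $O(\log X)$ remaining terms, sum over $r$, and keep the value of $M$ that contributes most. The weights are $w_r(y)=y^{-1/2}\phi(y)\mathcal V_r(yM/\sqrt X)$.
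\end{proof}

We shall also use the classical fourth moment \cite[Chapter 10]{Montgomery}, in the form
\begin{equation}\label{eq:fourth}
  \sum_{r\le R}\bigl|L(\half+it_r,\chi_r)\bigr|^4\ll X^{1+\epsilon}.
\end{equation}

\section{The reduction}\label{sec:reduction}

\subsection{Notation}

Let $G=\SL_2(\R)$ and $\Gamma=\SL_2(\Z)$. Let $\Mc_N$ be the set of integer matrices of determinant $N\ge1$, and for $\gamma\in\Mc_N$ put $\hat\gamma=N^{-1/2}\gamma\in G$. When $(N,q)=1$ these matrices permute $\PP=\PP^1(\Z/q\Z)$. A character modulo $q$ defines functions on column vectors in $\Z^2$ and on $\PP$ by
\[
  \chi(n,m)=\chi([n:m])=\chi(n)\bar\chi(m).
\]
We write $e_1$ for the column vector $(1,0)$, and $\infty=[1:0]$.

On the part of $G$ with positive lower left entry we use the coordinates
\[
  g=\begin{pmatrix}\mu u&\mu us-\mu^{-1}\\ \mu&\mu s\end{pmatrix},\qquad dg=\mu\dd\mu\dd u\dd s .
\]
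This is a Haar measure, being Lebesgue measure on the first column times $ds$.

Fix $K$ with $1\le K\le T^{1/2}$, and put $\Delta=T/K^2\ge1$. A \emph{profile of height $t$ and scale $\mu_0$}, where $K/3\le\mu_0\le K$, is a function on $G$ of the form
\[
  F(g)=u^{-it}W(u,\mu/K,s),
\]
where $W$ is smooth with partial derivatives of each order $O(1)$, which vanishes unless
\begin{equation}\label{eq:support}
  \mu\in[\mu_0,1.01\mu_0],\qquad\mu u\in[\mu_0,1.01\mu_0],\qquad|s|\le1 .
\end{equation}
For two primitive characters $\chi,\chi'$ modulo $q$ and two profiles $F,F'$ we define
\begin{equation}\label{eq:HJ}
  H(\beta)=\sum_{x\in\PP}\chi(\beta x)\overline{\chi'(x)},\qquad J(h)=\frac1{K^2}\int_GF(hg)\overline{F'(g)}\dd g .
\end{equation}

The amplifier is a set $\Ac$ of one of two kinds. In the \emph{unamplified case}, $P=1$ and $\Ac=\{1\}$. In the \emph{amplified case}, $(\log X)^2\le P\le q^{1/4}$ and $\Ac$ consists of the primes in $[P,2P]$ that do not divide $q$. In both cases $|\Ac|\gg P/\log X$.

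\subsection{From the points to a sum over matrices}

\begin{proposition}\label{prop:reduction}
There are profiles $F_{r,\ell}$, for $r\le R$ and $\ell\in\Ac$, of height $t_r$ and of scale depending only on $\ell$, such that
\[
  \Sigma^2\ \ll\ X^\epsilon\Bigl(R^2+\frac{\Delta}{P^3}\sum_{r,r'\le R}\bigl(|S_1(r,r')|+|S_2(r,r')|\bigr)\Bigr),
\]
where
\[
  S_1(r,r')=\sum_{\ell\in\Ac}\ell\sum_{\beta\in\Gamma}H(\beta)J_{\ell,\ell}(\beta),\qquad
  S_2(r,r')=\sum_{\ell,\ell'\in\Ac}\ \sum_{\beta\in\Mc_{\ell\ell'}}H(\beta)J_{\ell,\ell'}(\hat\beta).
\]
Here $H$ is formed from $\chi_r,\chi_{r'}$, and $J_{\ell,\ell'}$ from $F_{r,\ell},F_{r',\ell'}$. In the unamplified case $S_2$ is omitted.
\end{proposition}

\begin{proof}
Take $M$ and $w_r$ from Lemma~\ref{lem:afe}. Define $\Theta_r$ on $\R^2$, supported in the positive quadrant, by
\[
  \Theta_r(n,m)=(n/m)^{-it_r}w_r(n/M)\overline{w_r(m/M)} .
\]
Then $|A_r|^2=\sum_{v\in\Z^2}\chi_r(v)\Theta_r(v)$.

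\smallskip\noindent\emph{1. Amplification.} Let $\ell\in\Ac$ be prime. The lattices $\gamma\Z^2$ with $\gamma\in\Mc_\ell/\Gamma$ are the $\ell+1$ sublattices of index $\ell$. A vector lies in all of them if it is divisible by $\ell$, and in exactly one otherwise. Hence
\begin{equation}\label{eq:amp}
  \sum_{\gamma\in\Mc_\ell/\Gamma}\ \sum_{v\in\Z^2}\chi_r(\gamma v)\Theta_r(\gamma v)
  =|A_r|^2+\ell\,\Bigl|\sum_n\chi_r(n)n^{-it_r}w_r\Bigl(\frac{\ell n}M\Bigr)\Bigr|^2\ \ge\ |A_r|^2 .
\end{equation}
For $\ell=1$ the left side equals $|A_r|^2$. Put $n_\xi=\mat1\xi01$ and $\Gamma_\infty=\{n_\xi:\xi\in\Z\}$. Every non-zero $v$ is uniquely $\nu\gamma_0e_1$ with $\nu\ge1$ and $\gamma_0\in\Gamma/\Gamma_\infty$. So the left side of \eqref{eq:amp} equals
\begin{equation}\label{eq:nu}
  \sum_{\substack{\nu\le2M\\(\nu,q)=1}}\ \sum_{\gamma\in\Mc_\ell/\Gamma_\infty}\chi_r(\gamma\infty)\Theta_r(\nu\gamma e_1).
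\end{equation}

\smallskip\noindent\emph{2. Closed horocycles.} Fix a smooth function $\psi$ supported in $[-1,1]$ with $\int\psi=1$. Let $\lambda_0=M/(K\sqrt P)$, and for $\lambda_0\le\lambda\le2\lambda_0$ put
\[
  F^\lambda_{r,\ell}(g)=\psi(s)\,\Theta_r\bigl(\lambda\sqrt\ell\,ge_1\bigr)=u^{-it_r}\psi(s)\,w_r\Bigl(\frac{\mu u}{\mu_0}\Bigr)\overline{w_r\Bigl(\frac\mu{\mu_0}\Bigr)},\qquad\mu_0=\frac M{\lambda\sqrt\ell}.
\]
This is a profile of height $t_r$ and scale $\mu_0\in[K/3,K]$. For $g\in G$ and $x\in\PP$ let
\begin{equation}\label{eq:G}
  \Gc_\lambda(g,x)=\sum_{r\le R}\sum_{\ell\in\Ac}\sum_{\gamma\in\Mc_\ell}\chi_r(\gamma x)F^\lambda_{r,\ell}(\hat\gamma g).
\end{equation}
The sum is locally finite, and $\Gc_\lambda(\gamma g,\gamma x)=\Gc_\lambda(g,x)$ for $\gamma\in\Gamma$.

Put $a_\rho=\diag(\rho^{-1},\rho)$, and take $\rho=\lambda/\nu$. Then $\lambda n_\xi a_\rho e_1=\nu e_1$. Since $n_\xi a_\rho=a_\rho n_{\rho^2\xi}$, the coordinate $s$ of $\hat\gamma n_\xi a_\rho$ is $\rho^2\xi$ plus a constant. Unfolding the sum over $\Gamma_\infty$ gives
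\[
  \rho^2\int_0^1\Gc_\lambda(n_\xi a_\rho,\infty)\dd\xi=\sum_{r,\ell}\ \sum_{\gamma\in\Mc_\ell/\Gamma_\infty}\chi_r(\gamma\infty)\Theta_r(\nu\gamma e_1).
\]
Combine this with \eqref{eq:amp} and \eqref{eq:nu}, and integrate against $d\lambda/\lambda$. With $\Gc^*=\sup_\lambda|\Gc_\lambda|$ we obtain
\[
  |\Ac|\sum_r|A_r|^2\ll\sum_{\nu\le2M}\int_{\lambda_0/\nu}^{2\lambda_0/\nu}\int_0^1\Gc^*(n_\xi a_\rho,\infty)\,\rho\dd\xi\dd\rho .
\]
The domain of the $\nu$-th integral has measure $\ll(\lambda_0/\nu)^2$. By Cauchy's inequality in each integral,
\begin{equation}\label{eq:horo}
  \Bigl(|\Ac|\sum_r|A_r|^2\Bigr)^2\ll\lambda_0^2(\log X)^2\int_0^{2\lambda_0}\int_0^1\Gc^*(n_\xi a_\rho,\infty)^2\,\rho\dd\xi\dd\rho .
\end{equation}

\smallskip\noindent\emph{3. Thickening.} Let $k_\theta=\mat{\cos\theta}{-\sin\theta}{\sin\theta}{\cos\theta}$. Differentiation along $g\mapsto gk_\theta$ is the operator
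\[
  \partial_\theta=-\mu^{-2}\partial_u+\mu s\,\partial_\mu-(1+s^2)\partial_s ,
\]
which commutes with left translation. Since $|t_r|\mu^{-2}\ll\Delta$ on \eqref{eq:support}, the four functions
\[
  (\lambda\partial_\lambda)^i(\Delta^{-1}\partial_\theta)^jF^\lambda_{r,\ell},\qquad i,j\in\{0,1\},
\]
are profiles of the same height and scale as $F^\lambda_{r,\ell}$. For $g=n_\xi a_\rho k_\theta$ the Haar measure is a constant multiple of $\rho\dd\xi\dd\rho\dd\theta$. Put
\[
  \Bc=\{n_\xi a_\rho k_\theta:\ 0\le\xi<1,\ 0<\rho\le2\lambda_0,\ |\theta|\le\Delta^{-1}\}.
\]
On a fixed rectangle one has Sobolev's inequality $\sup|f|^2\ll\sum_{i,j\le1}\iint|\partial_1^i\partial_2^jf|^2$. We apply it in the variables $\log\lambda$ and $\Delta\theta$, integrate over $\xi$ and $\rho$, and then fix the $\lambda$, $i$ and $j$ that contribute most. This shows that the double integral in \eqref{eq:horo} is
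\begin{equation}\label{eq:thick}
  \ll\Delta\int_{\Bc}|\Gc(g,\infty)|^2\dd g ,
\end{equation}
where $\Gc$ is defined as in \eqref{eq:G} from profiles $F_{r,\ell}$ of the kind stated in the proposition.

By the invariance of $\Gc$,
\[
  \int_{\Bc}|\Gc(g,\infty)|^2\dd g=\int_{\Gamma\backslash G}\sum_{x\in\PP}|\Gc(g,x)|^2\,\#\{\gamma\in\Gamma:\gamma\infty=x,\ \gamma^{-1}g\in\Bc\}\dd g .
\]
We bound the cardinality. Each $\gamma$ counted is determined by the primitive vector $v=\gamma e_1$, because $0\le\xi<1$ in $\Bc$. The point $g^{-1}v=\rho k_{-\theta}e_1$ lies in a convex sector with vertex $0$ and area $4\lambda_0^2/\Delta$. Two different such vectors $v$ are not parallel, and their determinant is divisible by $q$ since both reduce to $x$. Order the points $g^{-1}v$ by argument. Consecutive points form with the origin triangles that lie in the sector, have disjoint interiors, and have area at least $q/2$. So the cardinality is at most
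\[
  1+\frac{8\lambda_0^2}{q\Delta}=1+\frac{8M^2}{PX}\ll X^{2\delta}.
\]
Taking $\delta$ small, we conclude from Lemma~\ref{lem:afe}, \eqref{eq:horo} and \eqref{eq:thick} that
\begin{equation}\label{eq:norm}
  \Sigma^2\ll X^\epsilon\Bigl(R^2+\frac\Delta{K^2P^3}\int_{\Gamma\backslash G}\sum_{x\in\PP}|\Gc(g,x)|^2\dd g\Bigr).
\end{equation}

\smallskip\noindent\emph{4. Unfolding.} Open the square. In the conjugated factor write the matrix as $\gamma_1\gamma_0$, with $\gamma_1\in\Mc_{\ell'}/\Gamma$ and $\gamma_0\in\Gamma$. Use the sum over $\gamma_0$ to extend the integral to $G$, and replace $(g,x)$ by $(\hat\gamma_1^{-1}g,\gamma_1^{-1}x)$. The integral in \eqref{eq:norm} becomes
\[
  K^2\sum_{r,r'}\sum_{\ell,\ell'}\ \sum_{\gamma_1\in\Mc_{\ell'}/\Gamma}\ \sum_{\gamma\in\Mc_\ell}H(\beta)J_{\ell,\ell'}(\hat\beta),\qquad\beta=\ell'\gamma\gamma_1^{-1}\in\Mc_{\ell\ell'}.
\]
In the unamplified case this is $K^2\sum_{r,r'}S_1$. In the amplified case a given $\beta$ occurs once for each $\gamma_1$ with $\beta\gamma_1\equiv0\pmod{\ell'}$, that is, once for each line in the kernel of $\beta$ modulo $\ell'$. There is one such line unless $\beta\equiv0\pmod{\ell'}$. In that event $\ell=\ell'$ and $\beta\in\ell\Gamma$, and there are $\ell+1$ lines. The integral is therefore $K^2\sum_{r,r'}(S_1+S_2)$.
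\end{proof}

\section{The local factors}\label{sec:local}

\subsection{The integral}

Let $F,F'$ be profiles of heights $t,t'$, where $T\le1+|t|,1+|t'|\le2T$, and let $W,W'$ be their amplitudes. For $h=\mat abcd\in G$ put
\[
  j=cu+d,\qquad u'=\frac{au+b}{cu+d}.
\]
If $g$ has coordinates $(u,\mu,s)$ and $j>0$, then $hg$ has coordinates $(u',\mu j,s-c/(\mu^2j))$. Hence
\begin{equation}\label{eq:J}
  J(h)=\int(u')^{-it}u^{it'}\,\Wc\Bigl(u,u',j,\frac c{K^2}\Bigr)\dd u,
\end{equation}
where
\[
  \Wc(u,u',j,w)=\iint W\Bigl(u',zj,s-\frac w{z^2j}\Bigr)\overline{W'(u,z,s)}\,z\dd z\dd s .
\]
The function $\Wc$ is smooth, with derivatives of each order $O(1)$. By \eqref{eq:support} it is supported where
\begin{equation}\label{eq:Wsupp}
  u,u'\in[0.99,1.01],\qquad\tfrac14\le j\le4,\qquad|w|\le3 .
\end{equation}
If the two scales are equal, then on the support we have in addition
\begin{equation}\label{eq:narrow}
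  j\in[0.99,1.01],\qquad ju'/u\in[0.99,1.01].
\end{equation}

\begin{lemma}\label{lem:J}
We have $J(h)\ll1$. If the integrand in \eqref{eq:J} is not identically zero, then the following hold.
\begin{enumerate}
\item[(i)] The matrix $h$ is not antidiagonal, $|c|\le3K^2$, and all entries of $h$ are $O(1+|c|)$. If $|c|>100$, then $a/c$, $-b/c$ and $-d/c$ lie in $[\half,2]$.
\item[(ii)] If $h$ is diagonal, then $J(h)\ll(1+|t-t'|)^{-2}$.
\item[(iii)] If the scales are equal and $h\in\Gamma$ is not the identity, then $bc\ne0$ and $J(h)\ll(T|c|)^{-1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first bound is clear. For antidiagonal $h$ the numbers $u$ and $u'$ have opposite signs. The rest of (i) follows from \eqref{eq:Wsupp} and the identities
\begin{equation}\label{eq:entries}
  d=j-cu,\qquad a=cu'+j^{-1},\qquad b=ju'-au .
\end{equation}
In (ii) we have $u'=a^2u$ with $a\asymp1$, and we integrate by parts twice.

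For (iii), suppose first that $bc=0$, so that $a=d=\pm1$. If $c=0$, then $d=j$ forces $d=1$, and $u'=u+b$ forces $b=0$. If $b=0$, then $a=ju'/u$ forces $a=1$, and $j=cu+1$ forces $c=0$ by \eqref{eq:narrow}. So $bc\ne0$, and then $|bc|\gg c^2$ by (i).

Put $u=e^\xi$ and
\[
  \varrho=\frac{j^2u'}u=acu+ad+bc+\frac{bd}u .
\]
By \eqref{eq:narrow}, $\varrho\in[0.98,1.03]$. The phase $\varphi(\xi)=t'\xi-t\log u'$ satisfies $\varphi'=t'-t/\varrho$, and so $\varphi''=t\varrho'/\varrho^2$. Using $ad=1+bc$ we find
\[
  (\varrho')^2=\Bigl(acu-\frac{bd}u\Bigr)^2=(\varrho-ad-bc)^2-4abcd=(\varrho-1)^2-4bc\varrho .
\]
As $bc$ is a non-zero integer, it must be negative, and $|\varrho'|\gg|c|$. Thus $|\varphi''|\gg|tc|$. Each of $u$, $u'$, $j$ and $ju'/u$ is monotone in $u$ where $u,j>0$. So \eqref{eq:Wsupp} and \eqref{eq:narrow} define an interval, on which the amplitude has bounded variation. Van der Corput's second derivative estimate proves (iii) when $T\ge2$. When $T<2$ we have $c\ll1$, and $J\ll1$ suffices.
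\end{proof}

\subsection{The character sum}

Let $\beta=\mat abcd$ be an integer matrix whose determinant is prime to $q$. By the Chinese remainder theorem,
\[
  H(\beta)=\prod_{p\mid q}H_p(\beta),\qquad H_p(\beta)=\sum_{x\in\F_p}\chi_p(ax+b)\bar\chi_p(cx+d)\bar\chi_p'(x).
\]
The components $\chi_p,\chi'_p$ are non-trivial, because $\chi,\chi'$ are primitive. If $\beta$ is neither diagonal nor antidiagonal modulo $p$, then one of $ax+b$ and $cx+d$ has a root in $\F_p^\times$, which is not a root of the other. Weil's bound for multiplicative character sums then gives
\begin{equation}\label{eq:weil}
  |H_p(\beta)|\le2\sqrt p .
\end{equation}
In all cases $|H_p(\beta)|\le p$.

\begin{lemma}\label{lem:count}
Let $(N,q)=1$ and $E\ge1$. The sum of $|H(\beta)|$ over those $\beta\in\Mc_N$ which are neither diagonal nor antidiagonal, and whose entries are at most $E$ in absolute value, is $\ll(qE)^\epsilon q^{1/2}E^2$.
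\end{lemma}

\begin{proof}
We may assume that $N\le2E^2$. By \eqref{eq:weil},
\[
  |H(\beta)|\le2^{\omega(q)}q^{1/2}\gcd(a,d)^{1/2}\gcd(b,c)^{1/2}\le2^{\omega(q)}q^{1/2}\bigl(\gcd(a,d)+\gcd(b,c)\bigr).
\]
If $abcd\ne0$, each of the pairs $(a,d)$ and $(b,c)$ determines the other up to $O(E^\epsilon)$ choices, and $\sum_{1\le b,c\le E}\gcd(b,c)\ll E^{2+\epsilon}$. There are $O(E^{1+\epsilon})$ matrices with $abcd=0$, and for each of them the two greatest common divisors are at most $E$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:A}}

Consider the sum over $\beta\in\Gamma$ in $S_1(r,r')$. At the identity, $H$ vanishes unless $\chi_r=\chi_{r'}$, and is then at most $q$. By Lemma~\ref{lem:J}(ii) and the spacing of the points, the identity contributes $O(Rq)$ after summation over $r$ and $r'$.

The other matrices have $1\le|c|\le3K^2$. By Lemmas~\ref{lem:J} and~\ref{lem:count}, those with $Z\le|c|<2Z$ contribute $\ll X^\epsilon q^{1/2}Z^2(TZ)^{-1/2}$ for each pair $r,r'$. Summing over dyadic $Z$ and over $\ell$, we obtain in both the amplified and the unamplified case
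\begin{equation}\label{eq:S1}
  \frac\Delta{P^3}\sum_{r,r'}|S_1(r,r')|\ll\frac{X^\epsilon\Delta}P\bigl(Rq+R^2q^{1/2}K^3T^{-1/2}\bigr)=\frac{X^\epsilon}P\bigl(RXK^{-2}+R^2X^{1/2}K\bigr).
\end{equation}
Proposition~\ref{prop:A} follows from this and the unamplified case of Proposition~\ref{prop:reduction}.\qed

\section{The average over the determinant}\label{sec:det}

The following estimate supplies the extra cancellation in $S_2$. The factor before the bracket is what Lemma~\ref{lem:count} would give.

\begin{proposition}\label{prop:det}
Let $D,E,Y\ge1$. Let $f_1$ and $f_2$ be functions bounded by $1$ and supported on pairs of non-zero integers of absolute value at most $E$. For $1\le N\le D$ with $(N,q)=1$, let $\kappa_N$ be a function on $\Z$ which is bounded by $1$ and has total variation at most $Y$. Then
\begin{multline*}
  \sum_{\substack{N\le D\\(N,q)=1}}\ \sum_{\beta\in\Mc_N}f_1(a,d)f_2(b,c)\kappa_N(ad)H(\beta)\\
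  \ll(qE)^\epsilon q^{1/2}E^2D\Bigl(\frac1D+\frac{Yq^{1/2}}{E^2}+\frac Y{q^{1/2}}\Bigr)^{1/4},
\end{multline*}
uniformly in the primitive characters $\chi,\chi'$ modulo $q$.
\end{proposition}

\subsection{Hypergeometric sums}

For $p\mid q$ and $z\in\F_p\setminus\{0,1\}$ put
\[
  \Phi_p(z)=p^{-1/2}\sum_{y\in\F_p}\chi_p(1-zy)\bar\chi_p(1-y)\bar\chi'_p(y).
\]
We interpret $\Phi_p(m/n)$ as $0$ when $p\mid mn$. If $p\nmid abcd$, the substitution $x=-dy/c$ gives
\begin{equation}\label{eq:HPhi}
  H_p(\beta)=p^{1/2}\chi_p(b/d)\,\chi'_p(-c/d)\,\Phi_p\Bigl(\frac{ad}{bc}\Bigr).
\end{equation}
We also have
\[
  p^{3/2}\Phi_p(z)=\sum_{\substack{x_1,x_2,y_1,y_2\in\F_p^\times\\x_1x_2=zy_1y_2}}\e\Bigl(\frac{x_1+x_2-y_1-y_2}p\Bigr)(\chi_p\chi_p')(x_2)\bar\chi_p(y_1)\bar\chi'_p(y_2).
\]
To see this, put $x_1=zyy_1$ and $x_2=y_2/y$, and evaluate the Gauss sums over $y_1$ and $y_2$. The right side is Katz's hypergeometric sum for the pairs of characters $(1,\chi_p\chi'_p)$ and $(\chi_p,\chi'_p)$. These pairs have no member in common, since $\chi_p$ and $\chi'_p$ are non-trivial.

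We use the following facts from \cite[Section 8.2 and Theorem 8.4.2]{Katz}. Up to sign, $\Phi_p$ is the trace function of a lisse sheaf $\Fc$ of rank $2$ on $\PP^1\setminus\{0,1,\infty\}$ over $\F_p$. This sheaf is pure of weight $0$, tame and geometrically irreducible. Its local monodromy at $0$ has one Jordan block for each distinct character of the first pair, and likewise at $\infty$ for the second pair. So it is not scalar at either point. Its local monodromy at $1$ is a pseudoreflection whose determinant is given by the quotient of the products of the two pairs. Here that quotient is trivial, so the pseudoreflection is unipotent.

It follows that $|\Phi_p|\le2$. It also follows that the geometric monodromy group of $\Fc$ contains $\SL_2$, because it is an irreducible algebraic subgroup of $\mathrm{GL}_2$ containing a non-trivial unipotent element.

\begin{lemma}\label{lem:four}
Let $m_1,m_2,n_1,n_2$ be distinct elements of $\F_p$. For every $\xi\in\F_p$,
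\[
  \Bigl|\sum_{x\in\F_p}\Phi_p\Bigl(\frac{x+m_1}{x+n_1}\Bigr)\overline{\Phi_p\Bigl(\frac{x+m_1}{x+n_2}\Bigr)}\,\overline{\Phi_p\Bigl(\frac{x+m_2}{x+n_1}\Bigr)}\,\Phi_p\Bigl(\frac{x+m_2}{x+n_2}\Bigr)\e\Bigl(\frac{\xi x}p\Bigr)\Bigr|\le64\sqrt p .
\]
\end{lemma}

\begin{proof}
Let $U$ be the affine line with the four points $-m_i,-n_j$ removed. Let $\Fc_{ij}$ be the pullback of $\Fc$ by the automorphism $x\mapsto(x+m_i)/(x+n_j)$ of $\PP^1$. It is lisse on $U$, has non-scalar local monodromy at $-m_i$ and $-n_j$, and is unramified at the other two removed points. The summand is the trace function on $U$ of
\[
  \mathcal T=\Fc_{11}\otimes\Fc_{12}^\vee\otimes\Fc_{21}^\vee\otimes\Fc_{22}\otimes\mathcal L,
\]
where $\mathcal L$ is the rank one sheaf attached to $\e(\xi x/p)$.

For $(i,j)\ne(1,1)$ let $\Pi_{ij}$ be the kernel of the action of the geometric fundamental group of $U$ on $\Fc_{ij}$. This normal subgroup contains the inertia groups at $-m_1$ or those at $-n_1$, so it does not act on $\Fc_{11}$ by scalars. The Zariski closure of its image in $\mathrm{GL}(\Fc_{11})$ is therefore a non-central subgroup normalised by $\SL_2$, and hence contains $\SL_2$.

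Since $\SL_2$ is its own commutator subgroup, the closure of the image of $\Pi=[[\Pi_{12},\Pi_{21}],\Pi_{22}]$ also contains $\SL_2$. The group $\Pi$ lies in each of the three kernels, and it acts trivially on $\mathcal L$ because it is generated by commutators. As a representation of $\Pi$, then, $\mathcal T$ is a sum of eight copies of the irreducible representation $\Fc_{11}$. It has no coinvariants, and so $H^2_c(U_{\overline\F_p},\mathcal T)=0$.

The sheaf $\mathcal T$ has rank $16$, is tame at the finite points, and has Swan conductor at most $16$ at infinity. The Euler characteristic of $U$ is $-3$. The Grothendieck--Ogg--Shafarevich formula gives $\dim H^1_c\le48+16$. By Deligne's theorem \cite{Deligne} the eigenvalues of Frobenius on $H^1_c$ have modulus at most $\sqrt p$, and the trace formula completes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{prop:det}}

We may assume that $\kappa_N$ is supported in $[-E^2,E^2]$, at the cost of replacing $Y$ by $3Y$. We put $\kappa_N=0$ for all integers $N$ not covered by the statement.

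\smallskip\noindent\emph{1. Primes dividing an entry.} At the cost of a factor $16^{\omega(q)}$, fix the four numbers $q_a=(a,q)$, $q_b=(b,q)$, $q_c=(c,q)$ and $q_d=(d,q)$. Put
\[
  m_0=q_aq_d,\qquad n_0=q_bq_c,\qquad q_0=(abcd,q),\qquad q^*=(q_a,q_d)(q_b,q_c),\qquad q_1=q/q_0 .
\]
Since $(N,q)=1$, the numbers $m_0$ and $n_0$ are coprime. Hence
\begin{equation}\label{eq:q0}
  m_0n_0=q_0q^*,\qquad q^*\le\max(m_0,n_0).
\end{equation}

Let $p\mid q_0$. Modulo $p$ we can write $\beta=\diag(s_1,s_2)\,\beta_0\diag(s_3,1)$. Here $\beta_0$ is the fixed matrix obtained by replacing the non-zero entries by $1$, and $s_1,s_2,s_3$ are fixed Laurent monomials in those entries. A change of variable shows that
\[
  H_p(\beta)=\chi_p(s_1/s_2)\chi'_p(s_3)H_p(\beta_0).
\]
By \eqref{eq:weil}, $|H_p(\beta_0)|\le2\sqrt p$ unless $p\mid q^*$. For $p\mid q_1$ we use \eqref{eq:HPhi}. Altogether $H(\beta)$ is the product of a constant of modulus at most $2^{\omega(q)}(qq^*)^{1/2}$, a unimodular function of $(a,d)$, a unimodular function of $(b,c)$, and $\prod_{p\mid q_1}\Phi_p(ad/bc)$.

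Collect the terms with $ad=m$ and $bc=n$. It remains to bound $(qq^*)^{1/2}|\Lambda|$, where
\[
  \Lambda=\sum_{m,n}\alpha_m\alpha'_n\Kc(m,n),\qquad\Kc(m,n)=\kappa_{m-n}(m)\prod_{p\mid q_1}\Phi_p(m/n).
\]
The coefficients $\alpha_m$ and $\alpha'_n$ are $O(E^\epsilon)$. They are supported on the non-zero multiples of $m_0$ and of $n_0$, respectively, in $[-E^2,E^2]$.

The number of non-zero terms in $\Lambda$ is $O(E^2D/\max(m_0,n_0))$. If $\max(m_0,n_0)>D$, then \eqref{eq:q0} gives $(q^*)^{1/2}\Lambda\ll(qE)^\epsilon E^2D^{1/2}$, which is enough. So assume that $m_0,n_0\le D$.

\smallskip\noindent\emph{2. Removing the coefficients.} By Cauchy's inequality in $m$,
\[
  |\Lambda|^2\ll\frac{E^{2+\epsilon}}{m_0}\sum_{|n_1-n_2|\le D}|\alpha'_{n_1}\alpha'_{n_2}|\,\Bigl|\sum_m\Kc(m,n_1)\overline{\Kc(m,n_2)}\Bigr| .
\]
There are $O(E^2D/n_0^2)$ pairs here with $\alpha'_{n_1}\alpha'_{n_2}\ne0$. A second application of Cauchy's inequality, together with \eqref{eq:q0}, gives
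\begin{equation}\label{eq:box}
  (q^*)^2|\Lambda|^4\ll\frac{E^{6+\epsilon}D}{q_0^2}\,Q,\qquad
  Q=\sum_{m_1,m_2,n_1,n_2}\Kc(m_1,n_1)\overline{\Kc(m_1,n_2)}\,\overline{\Kc(m_2,n_1)}\,\Kc(m_2,n_2).
\end{equation}
The variables in $Q$ run over all integers.

\smallskip\noindent\emph{3. The sum over translations.} Write
\[
  m_1=x,\qquad m_2=x+h,\qquad n_1=x-N_1,\qquad n_2=x-N_2 .
\]
A triple $(h,N_1,N_2)$ contributes only if $N_1$, $N_2$, $N_1+h$ and $N_2+h$ all lie in $[1,D]$ and are prime to $q$. The $O(D^2)$ triples with $h(N_1-N_2)=0$ contribute $O(q^\epsilon D^2E^2)$ to $Q$.

Fix any other triple. The summand is the product of a function of $x$ of period $q_1$ and a weight formed from four of the functions $\kappa_N$. The weight is supported in $[-E^2,E^2]$ and has total variation $O(Y)$. For $p\mid q_1$, the shifts $0,h,-N_1,-N_2$ are distinct modulo $p$ unless $p\mid h(N_1-N_2)$. We use Lemma~\ref{lem:four} when they are distinct, and the trivial bound $16p$ when they are not. Every complete sum of the periodic factor against an additive character modulo $q_1$ is then
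\[
  \ll q^\epsilon q_1^{1/2}(h,q)^{1/2}(N_1-N_2,q)^{1/2}.
\]
By completion and partial summation, the sum over $x$ is
\[
  \ll q^\epsilon Y\bigl(q_1^{1/2}+E^2q_1^{-1/2}\bigr)(h,q)^{1/2}(N_1-N_2,q)^{1/2}.
\]
Since $\sum_{1\le h\le D}(h,q)\le2^{\omega(q)}D$, summing over the triples gives
\[
  Q\ll q^\epsilon\Bigl(D^2E^2+D^3Y\bigl(q^{1/2}+E^2q_0^{1/2}q^{-1/2}\bigr)\Bigr).
\]
In \eqref{eq:box} the factor $q_0^{-2}$ absorbs $q_0^{1/2}$, and we obtain
\[
  (q^*)^2|\Lambda|^4\ll(qE)^\epsilon E^8D^4\Bigl(\frac1D+\frac{Yq^{1/2}}{E^2}+\frac Y{q^{1/2}}\Bigr).
\]
Taking fourth roots proves the proposition.\qed

\section{The amplified estimate and the main theorems}\label{sec:end}

\subsection{Proof of Proposition \ref{prop:B}}

Take $K=T^{1/2}$, so that $\Delta=1$. If $P<(\log X)^2$, the assertion follows from Proposition~\ref{prop:A}. Otherwise we use the amplified case of Proposition~\ref{prop:reduction}. The contribution of $S_1$ is acceptable by \eqref{eq:S1}. It remains to treat $P^{-3}\sum_{r,r'}|S_2(r,r')|$. We write $\beta=\mat abcd$ and $N=\ell\ell'$, so that $P\le\sqrt N\le2P$, and we put $t=t_r$ and $t'=t_{r'}$.

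\smallskip\noindent\emph{1. The terms with $|c|\le200P$.} By Lemma~\ref{lem:J}(i), such a $\beta$ contributes only if its entries are $O(P)$ and it is not antidiagonal. For each pair $\ell,\ell'$ there are $O(1)$ diagonal matrices, and for these $H(\beta)=0$ unless $\chi_r=\chi_{r'}$. By Lemma~\ref{lem:J}(ii) they contribute $O(Rq/P)$ in total. By Lemma~\ref{lem:count} the others contribute
\[
  \ll X^\epsilon P^{-3}\cdot R^2\cdot P^2\cdot q^{1/2}P^2=X^\epsilon R^2q^{1/2}P\le X^\epsilon R^2q^{5/8}P^{1/2},
\]
since $P\le q^{1/4}$.

\smallskip\noindent\emph{2. Separation of the variables.} Fix $r,r'$, and split the remaining terms according to the sign $\sigma$ of $c$ and the range $ZP<|c|\le2ZP$, where $Z=200\cdot2^i$ with $i\ge0$. Then $|c|/\sqrt N>100$. By Lemma~\ref{lem:J}(i) we may assume that $Z\le6T$, and we may impose the conditions
\begin{equation}\label{eq:ranges}
  \sigma a,\ -\sigma b,\ -\sigma d\ \in\ [\half ZP,4ZP].
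\end{equation}
In the integral \eqref{eq:J} for $h=\hat\beta$, substitute $j=y|d/a|^{1/2}$. Then $\frac18\le y\le8$ on the support. By \eqref{eq:entries},
\[
  u=\Bigl|\frac dc\Bigr|(1+\eta y),\qquad u'=\Bigl|\frac ac\Bigr|\Bigl(1-\frac\eta y\Bigr),\qquad\eta=\sigma\Bigl(\frac N{|ad|}\Bigr)^{1/2},
\]
and $|\eta|\le4/Z\le1/50$. Therefore
\[
  J_{\ell,\ell'}(\hat\beta)=\frac1Z\Bigl|\frac ac\Bigr|^{-it}\Bigl|\frac dc\Bigr|^{it'}\int_{1/8}^8\Bigl(1-\frac\eta y\Bigr)^{-it}(1+\eta y)^{it'}\,\Omega\dd y,
\]
where
\[
  \Omega=\frac{Z\sqrt N}{|c|}\Bigl|\frac da\Bigr|^{1/2}\Wc\Bigl(u,u',j,\frac c{T\sqrt N}\Bigr).
\]
For fixed $\ell,\ell',y$, regard $\Omega$ as a function of the three real variables $|a|/ZP$, $|c|/ZP$ and $|d|/ZP$. It is smooth on $[\frac14,8]^3$, with derivatives of each order $O(1)$. Multiplying by a smooth cutoff equal to $1$ on $[\half,4]^3$ and applying Mellin inversion, we get
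\[
  \Omega=\int_{\R^3}\widetilde\Omega_{\ell,\ell',y}(\tau)\,|a|^{i\tau_1}|c|^{i\tau_2}|d|^{i\tau_3}\frac{d\tau}{(1+|\tau|)^4},\qquad\widetilde\Omega_{\ell,\ell',y}(\tau)\ll1 .
\]

\smallskip\noindent\emph{3. The main terms.} Fix $y$ and $\tau$. Apart from the factor $Z^{-1}$ and a bounded constant, the sum over $\ell,\ell',\beta$ now has the form treated in Proposition~\ref{prop:det}, with
\[
  E=4ZP,\qquad D=4P^2 .
\]
The functions $f_1,f_2$ carry the powers of $|a|,|c|,|d|$, the conditions \eqref{eq:ranges} and the condition on $c$. The remaining factor is
\[
  \kappa_N(m)=\Bigl(\sum_{\ell\ell'=N}\widetilde\Omega_{\ell,\ell',y}(\tau)\Bigr)\Bigl(1-\frac\eta y\Bigr)^{-it}(1+\eta y)^{it'},\qquad\eta=\sigma\Bigl(\frac N{|m|}\Bigr)^{1/2},
\]
for $\frac14Z^2P^2\le-m\le16Z^2P^2$, and $\kappa_N(m)=0$ otherwise. The sum over $\ell,\ell'$ has at most two terms. On this interval $\eta$ is monotone in $m$ and $O(1/Z)$, so we may take $Y\asymp T/Z$.

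Apply Proposition~\ref{prop:det}, and integrate over $y$ and $\tau$. The present range contributes to $P^{-3}S_2(r,r')$ an amount
\[
  \ll X^\epsilon q^{1/2}PZ\Bigl(\frac1{P^2}+\frac{Tq^{1/2}}{Z^3P^2}+\frac T{Zq^{1/2}}\Bigr)^{1/4}
  =X^\epsilon q^{1/2}P\Bigl(\frac{Z^4}{P^2}+\frac{ZTq^{1/2}}{P^2}+\frac{Z^3T}{q^{1/2}}\Bigr)^{1/4}.
\]
This increases with $Z$, and $Z\le6T$. So the sum over all the ranges is
\[
  \ll X^\epsilon\bigl(q^{1/2}TP^{1/2}+q^{5/8}T^{1/2}P^{1/2}+q^{3/8}TP\bigr).
\]
The third term is at most the first, since $P\le q^{1/4}$. Summing over $r$ and $r'$ gives $O(X^\epsilon R^2BP^{1/2})$, as required.\qed

\subsection{Proof of Theorem \ref{thm:large}}

Fix $\delta>0$ and put $U=V^4X^{-\delta}$. We have $\Sigma^2\ge R^2V^4$. Suppose that one of Propositions~\ref{prop:A} and~\ref{prop:B}, with $\epsilon=\delta/2$, gives $\Sigma^2\ll X^{\delta/2}(RC_1+R^2C_2)$ with $C_2\le U$. For large $X$ the second term can be absorbed into the left side, and so
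\begin{equation}\label{eq:absorb}
  R\ll X^{-\delta/2}C_1U^{-1}.
\end{equation}
There are four ranges of $U$.
\begin{enumerate}
\item If $U\le X^{1/2}$, then \eqref{eq:fourth} gives $R\ll XU^{-1}\le X^2U^{-3}$.
\item If $X^{1/2}<U\le q^{1/2}T$, use Proposition~\ref{prop:A} with $K=UX^{-1/2}$. Then \eqref{eq:absorb} gives $R\ll X^2U^{-3}$.
\item If $q^{1/2}T<U\le B$, use Proposition~\ref{prop:A} with $K=T^{1/2}$. Then $R\ll qU^{-1}\le qB^2U^{-3}$.
\item If $U>B$, use Proposition~\ref{prop:B} with $P=\min(U^2B^{-2},q^{1/4})$. When $P=U^2B^{-2}$ we get $R\ll qB^2U^{-3}$. When $P=q^{1/4}$ we have $U\ge q^{1/8}B\ge q^{3/4}$, so \eqref{eq:absorb} gives $R\ll X^{-\delta/2}$, and $R=0$.
\end{enumerate}
Since $X^2\le qB^2\le2(q^2T^2+q^{9/4}T)$, in every case
\[
  R\ll X^{3\delta}\bigl(q^2T^2+q^{9/4}T\bigr)V^{-12}.
\]
As $\delta$ is arbitrary, the theorem follows.\qed

\subsection{Proof of Theorem \ref{thm:main}}

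Consider first the primitive characters modulo $q>1$ and the heights $T\le1+|t|\le2T$. For each character, and each interval $[n,n+1]$ that meets this range, select a point of the intersection where $|L(\half+it,\chi)|$ is largest. The points with $n$ of a given parity are well-spaced. Those with $|L|\le1$ contribute $O(qT)$ to the sum of the twelfth powers. Theorem~\ref{thm:large} shows that only $O(\log X)$ dyadic ranges of larger values occur, and that each contributes $\ll X^\epsilon(q^2T^2+q^{9/4}T)$. Summing over dyadic ranges of the height proves the bound for primitive characters.

If $\chi$ modulo $q$ is induced by the primitive character $\chi^*$, then $|L(\half+it,\chi)|\le2^{\omega(q)}|L(\half+it,\chi^*)|$. The divisors of $q$ are squarefree, and the bound increases with the modulus. We sum over the conductors, using Heath-Brown's theorem $I(1,T)\ll T^{2+\epsilon}$ for conductor $1$. This proves Theorem~\ref{thm:main}.

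The same argument applied to \eqref{eq:fourth} bounds the fourth moment over all characters and $|t|\le T$ by $(qT)^{1+\epsilon}$. Corollary~\ref{cor:moments} follows by H\"older's inequality.\qed

\begin{remark}\label{rem:limit}
The restriction $T\ge q^{1/4}$ comes from the completion in Step 3 of the proof of Proposition~\ref{prop:det}. When $V^4$ is just above $q^{1/2}T$ the amplifier is very short, and the sum over $x$ has length about $T^2$. To treat smaller $T$ in this way one would need cancellation in the sum of Lemma~\ref{lem:four} over intervals shorter than the square root of the modulus. We have no such estimate for prime moduli.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BR} J. Bernstein and A. Reznikov, \emph{Sobolev norms of automorphic functionals}, Int. Math. Res. Not. 2002, no.~40, 2155--2174.

\bibitem{Burgess} D. A. Burgess, \emph{On character sums and $L$-series. II}, Proc. London Math. Soc. (3) \textbf{13} (1963), 524--536.

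\bibitem{Byk} V. A. Bykovskii, \emph{A trace formula for the scalar product of Hecke series and its applications}, J. Math. Sci. \textbf{89} (1998), 915--932.

\bibitem{dFP} A. de Faveri and M. Pandey, \emph{The sixth moment of the Riemann zeta function}, arXiv:2610.01035.

\bibitem{Deligne} P. Deligne, \emph{La conjecture de Weil. II}, Publ. Math. IH\'ES \textbf{52} (1980), 137--252.

\bibitem{DFI} W. Duke, J. Friedlander and H. Iwaniec, \emph{Bounds for automorphic $L$-functions}, Invent. Math. \textbf{112} (1993), 1--8.

\bibitem{FKM1} \'E. Fouvry, E. Kowalski and Ph. Michel, \emph{Algebraic twists of modular forms and Hecke orbits}, Geom. Funct. Anal. \textbf{25} (2015), 580--657.

\bibitem{FKM2} \'E. Fouvry, E. Kowalski and Ph. Michel, \emph{A study in sums of products}, Philos. Trans. Roy. Soc. A \textbf{373} (2015), 20140309.

\bibitem{HB} D. R. Heath-Brown, \emph{The twelfth power moment of the Riemann zeta-function}, Quart. J. Math. Oxford (2) \textbf{29} (1978), 443--462.

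\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc. Colloq. Publ. 53, 2004.

\bibitem{Jutila} M. Jutila, \emph{Lectures on a method in the theory of exponential sums}, Tata Inst. Fund. Res. Lectures on Math. and Phys. 80, Springer, 1987.

\bibitem{Katz} N. M. Katz, \emph{Exponential sums and differential equations}, Ann. of Math. Stud. 124, Princeton University Press, 1990.

\bibitem{Meurman} T. Meurman, \emph{The mean twelfth power of Dirichlet $L$-functions on the critical line}, Ann. Acad. Sci. Fenn. Ser. A I Math. Dissertationes \textbf{52} (1984).

\bibitem{MZ} X. Miao and H. Zhang, \emph{Sixth and twelfth moments of Dirichlet $L$-functions in prime power moduli}, arXiv:2611.24820.

\bibitem{MW} D. Mili\'cevi\'c and D. White, \emph{Twelfth moment of Dirichlet $L$-functions to prime power moduli}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{22} (2021), 1879--1898.

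\bibitem{Montgomery} H. L. Montgomery, \emph{Topics in multiplicative number theory}, Lecture Notes in Math. 227, Springer, 1971.

\bibitem{Motohashi} Y. Motohashi, \emph{A note on the mean value of the zeta and $L$-functions. III}, Proc. Japan Acad. Ser. A \textbf{62} (1986), 152--154.

\bibitem{Nunes} R. M. Nunes, \emph{The twelfth moment of Dirichlet $L$-functions with smooth moduli}, arXiv:1802.05180.

\bibitem{PY} I. Petrow and M. P. Young, \emph{The Weyl bound for Dirichlet $L$-functions of cube-free conductor}, Ann. of Math. (2) \textbf{192} (2020), 437--486.

\end{thebibliography}

\end{document}
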